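\documentclass[11pt,letterpaper]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Ga}{{\mathbb G}_a}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\HdR}{H^1_{\textup{dR}}}
\newcommand{\Hcr}{H^1_{\textup{cris}}}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Algebraic independence and $p$-adic coupling]{Algebraic independence and the $p$-adic coupling of mock modular forms with newforms}
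\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $p$-adic coupling of a mock modular form with a weight two newform is governed by two constants. Ahlgren and Samart, Guerzhoy, Tajima, and others have proved non-vanishing theorems for one of them. Period conjectures predict much more: apart from the relations forced by complex multiplication, these constants and the values of the mock modular form and of the Eichler integral at a $p$-adic point with algebraic $j$-invariant and non-torsion image should be algebraically independent.

We prove that two of these numbers are algebraically independent, for every rational newform of weight two and every good prime, split primes of CM forms excepted. This is a counterpart, at primes of good reduction, of a theorem of Chudnovsky on the Weierstrass $\zeta$-function. We derive it from a sharp bound for the linear relations over a field of transcendence degree one among the crystalline periods of a semiabelian variety. In level $32$, we find that two of $\Gamma_p(1/4)$ and two explicit hypergeometric values are algebraically independent.
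\end{abstract}

\maketitle

\section{Introduction} \label{sec_intro}

Let $g=\sum_{n\geq 1} b(n)q^n \in S_2(N)$ be a normalized newform on $\Gamma_0(N)$ with $b(n)\in\Z$, and let
\[
\cE_g=\sum_{n\geq 1}\frac{b(n)}{n}q^n
\]
be its Eichler integral. Let $f=f^++f^-$ be a weight zero harmonic Maass form which is good for $g$ in the sense of \cite{BOR}. By \cite[Theorem 1.1]{GKO}, we can choose $\alpha\in\C$ (and the constant term of $f$) so that
\[
\cF:=f^+-\alpha\cE_g\in\Q(\!(q)\!).
\]
Then $d\cF$ is a differential on $X_0(N)$ which is defined over $\Q$ and has no pole outside $\infty$.

Let $\pi:X_0(N)\to E$ be a modular parametrization with $\pi(\infty)=0$, and let $\omega$ be the differential on $E$ with $\pi^*\omega=d\cE_g$. The form $df^+$ is cohomologous to $-df^-$, which is a non-zero multiple of $\pi^*\overline{\omega}$. Hence $[d\cF]=\pi^*\eta$ for a class $\eta$ such that $\omega,\eta$ is a basis of $\HdR(E/\Q)$.

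Fix a prime $p\nmid N$ and embeddings $\Qb\subset\Qb_p\subset\C_p$. We denote by $\phi$ the crystalline Frobenius on $\HdR(E/\Q_p)$. We call $p$ {\sl admissible} unless $g$ has complex multiplication by a field in which $p$ splits. In particular, $p$ is admissible if $b(p)=0$. The following facts are essentially known (cf. \cite{BGK,CC,Guerzhoy,Tajima}).

\begin{prop} \label{prop_coupling}
Let $p$ be admissible. There are unique $\beta,\gamma\in\Q_p$ such that
\begin{equation} \label{equ_beta_gamma}
\eta=\beta\omega+\frac{\gamma}{p}\,\phi\omega .
\end{equation}
The matrix of $\phi$ in the basis $\omega,\eta$ has entries in $\Q(\beta,\gamma)$. The series
\begin{equation} \label{equ_bounded}
\cF(q)-\beta\cE_g(q)-\frac{\gamma}{p}\cE_g(q^p)
\end{equation}
has $p$-adically bounded coefficients, and if $b(p)=0$, this property determines $\beta$ and $\gamma$. If $g$ has complex multiplication, then $\beta$ is algebraic.
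\end{prop}

\begin{proof}
If $\phi\omega\in\Q_p\omega$, then a multiple of the Frobenius endomorphism lifts to $E/\Z_p$ by \cite[Theorem 3.15]{BO}. In that case $E$ has complex multiplication by a field which embeds into $\Q_p$, and $p$ is not admissible. Thus $\omega,\phi\omega$ is a basis. This gives \eqref{equ_beta_gamma} with $\gamma\neq0$, and the claim about the matrix follows from $\phi^2=b(p)\phi-p$.

The expansion at $\infty$ maps $\HdR(X_0(N)/\Q_p)$ to the de Rham cohomology of $\Z_p(\!(q)\!)^\wedge[1/p]$, and $\phi$ becomes the substitution $q\mapsto q^p$ (cf. \cite[Section 5]{Katz}). Thus \eqref{equ_beta_gamma} implies that \eqref{equ_bounded} is bounded. If $b(p)=0$, then the coefficients of $q^{p^{2n}}$ and $q^{p^{2n+1}}$ in $x\cE_g(q)+y\cE_g(q^p)$ are $x(-p)^{-n}$ and $y(-p)^{-n}$, which proves the uniqueness.

Finally, if $g$ has complex multiplication, then $p$ is inert, and $\phi$ interchanges the two eigenlines of the CM field. These lines are defined over $\Qb$. One of them contains $\omega$, so the other contains $\eta-\beta\omega$.
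\end{proof}

For $b(p)=0$, the number $\gamma$ is the exceptional constant of the $p$-adic coupling of \cite{GKO,BGK}, in the normalization of \cite{Guerzhoy}. Whether it can vanish was asked in \cite{BGK,EGO,GKO}. Ahlgren and Samart \cite{AS} settled the case $N=32$. Guerzhoy \cite{Guerzhoy} proved that $\gamma\neq0$ for every $g$ as above and almost all $p$ with $b(p)=0$, and Tajima \cite{Tajima} extended the non-vanishing to higher weights.

Guerzhoy also points out that $\beta$ and $\gamma$ are parallel to quantities built from the complex periods of $E$, and recalls that the complex counterpart of $\gamma$ is transcendental in his example. In the complex setting, such quantities are known to be related to the {\sl values} of elliptic integrals by a theorem of Chudnovsky \cite[Chapter 7]{Chudnovsky}: if $\wp$ has algebraic invariants, $\Omega\neq0$ is a period with quasi-period $H$, and $u\notin\Q\Omega$ is such that $\wp(u)$ is algebraic, then
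\begin{equation} \label{equ_chud}
H/\Omega \quad\text{and}\quad \zeta(u)-(H/\Omega)u
\end{equation}
are algebraically independent. Bertrand \cite{Bertrand} obtained $p$-adic results of this type for Tate curves, where a uniformization is available. In the case of good reduction, the expected statements are instances of the conjectures of Andr\'e \cite{Andre} and of Ancona and Fr\u{a}\c{t}il\u{a} \cite{AF}; see \cite{Mohajer} for conditional consequences. Far-reaching theorems on complex periods have recently been announced (see the account in \cite{Xiang}). They concern the Betti--de Rham comparison, and we do not use them.

Both $\cE_g$ and $\cF$ converge on the punctured open unit disc of $\C_p$, because their derivatives have bounded coefficients. Our first result is the following.

\begin{thm} \label{thm_modular}
Let $p$ be admissible. Let $q_0\in\C_p$ be such that $0<|q_0|_p<1$, $j(q_0)$ is algebraic, and $\cE_g(q_0)\neq0$. Then two of the numbers
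\[
\beta,\quad\gamma,\quad\cE_g(q_0),\quad\cF(q_0)
\]
are algebraically independent over $\Q$. If $g$ has complex multiplication, then two of $\gamma$, $\cE_g(q_0)$, $\cF(q_0)$ are algebraically independent.
\end{thm}

The condition $\cE_g(q_0)\neq0$ means that the point $\pi(q_0)\in E(\Qb)$ has infinite order. The primes $2$ and $3$ are allowed.

For $g=\eta^2(4\tau)\eta^2(8\tau)\in S_2(32)$, the example of \cite{EGO,AS,Guerzhoy}, all these numbers are values of classical functions. We write $\Gamma_p$ for Morita's $p$-adic $\Gamma$-function.

\begin{thm} \label{thm_32}
Let $p\equiv3\pmod4$, and let $x$ be an algebraic number with $0<|x|_p<p^{-4/(p^2-1)}$, for instance $x=p$. Then two of the $p$-adic numbers
\[
\Gamma_p(1/4),\qquad {}_2F_1\left(\tfrac14,\tfrac12;\tfrac54;x\right),\qquad {}_2F_1\left(-\tfrac14,\tfrac12;\tfrac34;x\right)
\]
are algebraically independent over $\Q$.
\end{thm}

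\begin{rem}
These theorems fall short of what is conjectured, namely the algebraic independence of all four numbers in Theorem \ref{thm_modular} (all three in the CM case). In particular, we do not prove that $\beta$ and $\gamma$ are algebraically independent when $g$ has no complex multiplication; Remark \ref{rem_sharp} explains where the method stops. We also prove nothing about weights larger than two.
\end{rem}

In Section \ref{sec_overview}, we state Theorem \ref{thm_abelian} on abelian varieties of any dimension and our main result, Theorem \ref{thm_main}, and we show that they imply Theorem \ref{thm_modular}. Section \ref{sec_example} treats the example and contains the proof of Theorem \ref{thm_32}. Theorem \ref{thm_main} is proved in Section \ref{sec_proof}.

\section{Overview of the proof} \label{sec_overview}

All varieties over $\Qb$ below are defined over a number field $k$. We denote by $K\supset k$ a finite extension of $\Q_p$, by $\cO$ its ring of integers, and by $\varpi$ a uniformizer. Both $k$ and $K$ are enlarged whenever convenient. A bar denotes the reduction modulo $\varpi$.

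For an abelian variety $A$, let $\Pic^\natural(A)$ be the group of line bundles with integrable connection on $A$. It is the universal vector extension of the dual of $A$, and its Lie algebra is $\HdR(A)$; see \cite{MM}. Every $x\in\Pic^\natural(A)(K)$ lies in a compact subgroup, and so has a logarithm $\log x\in\HdR(A)\otimes K$. The coordinates of $\log x$ are Coleman integrals of the first and the second kind \cite{Coleman}.

\begin{thm} \label{thm_abelian}
Let $A$ be a simple abelian variety over $\Qb$ with good reduction $\bar A$, and let $\phi$ be an endomorphism of $\bar A$ which does not belong to $\End(A)\otimes\Q$. Let $x=(\cP,\nabla)\in\Pic^\natural(A)(\Qb)$, where $\cP$ has infinite order. Then the entries of $\phi^*$ and the coordinates of $\log x$, in a basis of $\HdR(A/\Qb)$, generate a field of transcendence degree at least two.
\end{thm}

By Tate's theorem, such a $\phi$ exists at every place of good reduction if $A$ has no complex multiplication.

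\begin{proof}[Theorem \ref{thm_abelian} implies Theorem \ref{thm_modular}]
We identify $\Pic^\natural(E)$ with the universal vector extension $E^\natural$ of $E$. The space $\HdR(E)$ consists of the invariant forms on $E^\natural$, so $\omega,\eta$ are coordinates on $\Lie E^\natural$ defined over $\Q$.

Choose a section $s$ of $E^\natural\to E$ with $s(0)=0$ on an affine neighborhood of the zero section over $\Z_{(p)}$. The differential $s^*\eta$ represents the class $\eta$. Hence there is a function $h\in\Q(X_0(N))$ such that
\[
\cE_g(q)=\omega\big(\log s(\pi(q))\big),\qquad \cF(q)=\eta\big(\log s(\pi(q))\big)+h(q).
\]
These are identities of Laurent series, and therefore of meromorphic functions on the residue disc $|q|_p<1$. In particular, $h$ is finite at $q_0$. Since $q_0$ is an algebraic point of $X_0(N)$, both $h(q_0)$ and $x=s(\pi(q_0))$ are algebraic. Thus the coordinates of $\log x$ lie in $\Qb(\cE_g(q_0),\cF(q_0))$.

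The point $\pi(q_0)$ has infinite order because $\cE_g(q_0)\neq0$. No non-zero multiple of the Frobenius endomorphism lifts, because $\omega$ is not an eigenvector of $\phi$. It remains to apply Theorem \ref{thm_abelian} and Proposition \ref{prop_coupling}.
\end{proof}

In order to prove Theorem \ref{thm_abelian}, we trade the point $x$ for an extension of $A$ by $\Gm$. More generally, let $G/\Qb$ be an extension of an abelian variety $A$ of dimension $a$ with good reduction by a torus $\Gm^\rho$. It extends to a semiabelian scheme over $\cO$, and the same is true for its quotients. Let $G^\natural=G\times_AA^\natural$ be its universal vector extension, with vector part $V$, and let $\fg=\Lie G^\natural$. Then
\[
\HdR(G)=\fg^*,\qquad d(G):=\dim\fg=2a+\rho.
\]

A homomorphism $\iota:C\to\bar G$ from an abelian variety $C$ induces a map
\[
\iota^*:\HdR(G)\otimes\Qb_p\to\Hcr(C)\otimes\Qb_p,
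\]
which is functorial in $C$ and $G$. It has the following standard description. Lift $C$ to a formal abelian scheme $\cC$ over $\cO$, so that $\Hcr(C)\otimes K=\HdR(\cC)\otimes K$. Cover $\cC$ by finitely many affine open sets $U_i$, and lift $\iota$ to morphisms $\iota_i$ from $U_i$ to the $p$-adic completion of $G^\natural$. Then $\iota^*\eta$ is the class of the \v{C}ech--de Rham cocycle
\begin{equation} \label{equ_cocycle}
\big(\iota_i^*\eta,\ \eta(\log(\iota_i-\iota_j))\big).
\end{equation}
The image of $\iota^*$ has dimension $2\dim\iota(C)$. We say that $C$ {\sl generates} $G$ if its image in $\bar G'$ is non-zero for every non-zero quotient $G'$ of $G$.

\begin{thm} \label{thm_main}
Assume that $C$ generates $G$. Let $F\subset\Qb_p$ be an algebraically closed field of transcendence degree one over $\Q$. Then
\[
m(G):=\dim_F\{\eta\in\HdR(G)\otimes_{\Qb}F \ | \ \iota^*\eta=0\}\leq\tfrac12\,d(G).
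\]
\end{thm}

\begin{proof}[Theorem \ref{thm_main} implies Theorem \ref{thm_abelian}]
Let $G_\cP$ be the extension of $A$ by $\Gm$ obtained by removing the zero section from $\cP$. The connection form of $\nabla$ is an invariant form $\vartheta$ on $G_\cP$ which does not vanish on $\Gm$.

Choose an integer $e\geq1$ such that $ex=\exp(e\log x)$, and such that $e\log x$ is represented on the formal model of $A$ by a cocycle $(\omega_i,f_{ij})$ divisible by $p^2$. Then $[e]^*x=ex$ has local frames with connection forms $\omega_i$ and transition functions $\exp f_{ij}$. In other words, $[e]$ lifts locally to maps $\iota_i$ into $G_\cP$ with
\[
\iota_i^*\vartheta=\omega_i,\qquad \iota_i-\iota_j=\exp f_{ij}\in\Gm .
\]
These maps agree modulo $\varpi$. After a translation, they define a homomorphism $\iota_0:\bar A\to\bar G_\cP$ over $[e]$. By \eqref{equ_cocycle}, $\iota_0^*\vartheta=e\log x$, that is, $\iota_0^*(\vartheta-\log x)=0$.

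Now put $G=G_\cP\times G_\cP$, $C=\bar A$, and $\iota=(\iota_0,\iota_0\circ\phi)$. We claim that $C$ generates $G$. Let $G'$ be a quotient in which $C$ maps to zero. If the abelian part of $G'$ is non-zero, it maps onto $A$. We then obtain $u_1,u_2\in\End(A)$, not both zero, with $u_1+u_2\phi=0$. As $A$ is simple, $u_2$ is an isogeny, which contradicts the hypothesis on $\phi$. So $G'$ is a torus. But $G$ has no non-trivial characters, since $\cP$ has infinite order. Hence $G'=0$.

The kernel of $\iota^*$ contains the classes
\[
\mathrm{pr}_2^*\eta-\mathrm{pr}_1^*\phi^*\eta\quad(\eta\in\HdR(A)),\qquad \mathrm{pr}_1^*(\vartheta-\log x),\qquad \mathrm{pr}_2^*(\vartheta-\log x).
\]
If Theorem \ref{thm_abelian} were false, all of them would be defined over a field $F$ as in Theorem \ref{thm_main}. They span a space of dimension $2a+2$, while $d(G)=4a+2$. This is a contradiction.
\end{proof}

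The proof of Theorem \ref{thm_main} follows Gelfond's method. Assuming that $m(G)>d(G)/2$, we form a polynomial in algebraic functions on $G^\natural$ and in the integrals of the classes killed by $\iota^*$. As in Chudnovsky's work, its degree in these integrals is kept small. We then show that some derivative of this function at the origin is non-zero (Proposition \ref{prop_zero}), and yet too small $p$-adically (Proposition \ref{prop_small}) to lie in a field of transcendence degree one.

Over $\C$, such smallness comes from the period lattice. Here the exponential map converges only on a small ball, and the substitute for the lattice is the {\sl properness} of $C$. The condition $\iota^*\eta=0$ means that the integral of $\eta$ continues analytically along the whole of $C$. Modulo $\varpi^n$, the auxiliary function is therefore a section of a line bundle on an infinitesimal neighborhood of $C$. There are few such sections, because the conormal bundle is a successive extension of trivial bundles.

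\section{Example} \label{sec_example}

In this section, $g=\eta^2(4\tau)\eta^2(8\tau)$ and $p\equiv3\pmod4$. The curve $E\cong X_0(32)$ has the equation $Y^2=4X^3+16X$ and complex multiplication by $\Q(\sqrt{-1})$. In the parameter $t=-2X/Y$, the integrals of $dX/Y$ and $X\,dX/Y$ are
\[
l(t)=\sum_{n\geq0}\binom{2n}{n}\frac{4^nt^{4n+1}}{4n+1},\qquad
\xi(t)=-\frac1t+\frac12\sum_{n\geq1}\binom{2n}{n}\frac{4^nt^{4n-1}}{4n-1}.
\]
We use the following facts from \cite[Theorem 2 and Section 3]{Guerzhoy}. One may take $\alpha=0$. The modular function $t$ has an expansion $t(q)\in q+q^2\Z_p[\![q]\!]$, and
\begin{equation} \label{equ_32}
\cE_g=l(t(q)),\qquad \cF=-\xi(t(q)),\qquad \gamma=\pm\frac{8}{\Gamma_p(1/4)^2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_32}]
Choose $t_0$ with $16t_0^4=x$. The series $t(q)$ is a bijection of the open unit disc, so $t_0=t(q_0)$ with $0<|q_0|_p<1$. The number $j(q_0)$ is algebraic because $t_0$ is. The identities
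\[
\binom{2n}{n}=4^n\frac{(1/2)_n}{n!},\qquad \frac1{4n+1}=\frac{(1/4)_n}{(5/4)_n},\qquad \frac1{4n-1}=-\frac{(-1/4)_n}{(3/4)_n}
\]
turn \eqref{equ_32} into
\[
\cE_g(q_0)=t_0\,{}_2F_1\left(\tfrac14,\tfrac12;\tfrac54;x\right),\qquad
\cF(q_0)=\frac{1+{}_2F_1\left(-\frac14,\frac12;\frac34;x\right)}{2t_0}.
\]
The formal group of $E$ over $\Z_p$ has height two, so its non-zero torsion points satisfy $\ord_p(t)\leq1/(p^2-1)$. By the assumption on $x$, the point $t_0$ is not one of them, and $\cE_g(q_0)\neq0$. The result now follows from Theorem \ref{thm_modular}.
\end{proof}

\begin{rem} \label{rem_sharp}
This example shows that Theorem \ref{thm_main} is sharp. For $G=E\times E$ and the graph $C$ of Frobenius, the kernel of $\iota^*$ has dimension $2=d(G)/2$ and is defined over $\Qb(\gamma)$. A curve without complex multiplication gives the same dimensions, so our argument cannot separate $\beta$ from $\gamma$. A single point of infinite order raises the dimension of the kernel to $4$ and $d(G)$ to $6$, and this breaks the equality.
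\end{rem}

\begin{rem}
Since $\cF=\zeta(\cE_g)$ here, the numbers $\cE_g(q_0)$ and $\cF(q_0)$ play the roles of $u$ and $\zeta(u)$ in \eqref{equ_chud}. The quotient $H/\Omega$ is an algebraic multiple of $\pi^2/\Gamma(1/4)^4$. Thus Chudnovsky's theorem implies the complex version of Theorem \ref{thm_32}, with $\Gamma(1/4)/\sqrt{\pi}$ in place of $\Gamma_p(1/4)$, at points of infinite order.
\end{rem}

\section{Proof of Theorem \ref{thm_main}} \label{sec_proof}

Assume that $2m(G)>d(G)$. Every quotient of $G$ is generated by $C$. We replace $G$ by a non-zero quotient for which $m(G)/d(G)$ is maximal, and $C$ by its image. Write $m=m(G)$, $d=d(G)$, and $c=\dim C\geq1$. Then $2m\geq d+1$, and
\begin{equation} \label{equ_semistable}
d\cdot m(G')\leq m\cdot d(G')\quad\text{for every quotient $G'$ of $G$.}
\end{equation}
Let $\eta_1,\dots,\eta_m\in\fg^*\otimes F$ be linearly independent classes killed by $\iota^*$.

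Choose a transcendental $\theta\in F$ with $|\theta|_p\leq1$, and coordinates $z=(z_1,\dots,z_d)$ on $\fg$ over $k$. After rescaling the linear forms $\eta_j(z)$, we may assume that their coefficients are integral over $\Z[\theta]$. We take $K$ so large that it contains these coefficients and $\theta$.

For a large integer $\nu$, we put
\begin{equation} \label{equ_parameters}
\begin{gathered}
S=\nu^m,\qquad r=\nu^d,\qquad D=\nu^{dm}=r^m=S^d,\\
T_0=C_0DS^2,\qquad T=(d+m)T_0+1,
\end{gathered}
\end{equation}
where the integer $C_0$ will be fixed in Proposition \ref{prop_zero}. No implied constant depends on $\nu$. The assumption $2m>d$ will be used only through the inequality $S^2\geq\nu r$.

\subsection*{The auxiliary function}
Fix a symmetric very ample line bundle $L$ on $A$ and a section $\sigma_0$ of $L$ with $\sigma_0(0)\neq0$. We use the same letters for their pull-backs to $G^\natural$. A section $\sigma$ of $L^e$ on $G^\natural$ has an {\sl expansion} $(\sigma/\sigma_0^e)(\exp z)\in k[\![z]\!]$.

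Fix a sufficiently divisible integer $\Delta$. For an integer $B\geq0$, we say that $\varphi\in k[\![z]\!]$ has {\sl size at most $B$} if
\begin{itemize}
\item all derivatives of $\Delta^B\varphi(\Delta z)$ at $0$ are algebraic integers, and
\item under every embedding $k\subset\C$, the series $\varphi$ converges and is bounded by $\exp(B)$ for $\max|z_i|\leq1/\Delta$.
\end{itemize}
Such bounds add up under multiplication.

\begin{prop} \label{prop_sections}
There is a linearly independent set $\Sigma$ of sections of $L^{3D}$ on $G^\natural$, defined over $k$, with
\[
|\Sigma|\gg D^a(DS)^\rho(DS^2)^a,
\]
such that every $\sigma\in\Sigma$ has the following properties.
\begin{itemize}
\item[(i)] It is an eigenvector of $\Gm^\rho$ with weight in $[0,DS]^\rho$, and it has degree at most $aDS^2$ along $V$.
\item[(ii)] Its expansion has size $O(DS^2\log\nu)$.
\item[(iii)] After multiplication by $p^{O(DS^2)}$, it extends to the model over $\cO$.
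\end{itemize}
\end{prop}

\begin{proof}
We construct two families of sections of $L$ and multiply them. We may assume that $G^\natural$, $L$, $\sigma_0$, and the coordinates $z$ are defined over $\cO_k[1/\Delta]$, and that $\sigma_0(0)$ is a unit there. The invariant derivatives at $0$ of a function which is regular along the zero section of this model are integral outside $\Delta$.

{\sl The torus.} A section of $L$ on $G$ of weight $\kappa\in\Z^\rho$ is the same as a section on $A$ of $L\otimes\cP_\kappa$, where $\cP_\kappa=\bigotimes\cP_i^{\kappa_i}$ for certain rigidified $\cP_i\in\Pic^0(A)$. Choose $x_i\in A(k)$ with $\tau_{x_i}^*L\cong L\otimes\cP_i$, where $\tau$ denotes the translation. For $x=\sum\kappa_ix_i$, we have an isomorphism of rigidified bundles
\[
L\otimes\cP_\kappa\cong\tau_x^*L\otimes(L|_x)^{-1}.
\]
It is an isometry for the canonical metrics at all places, and the Arakelov degree of $L|_x$ is the N\'eron--Tate height of $x$, which is $O(|\kappa|^2)$ (see \cite[Chapter 9]{BG}). By Minkowski's theorem, there is a non-zero $\varepsilon\in(L|_x)^{-1}$ of norm at most $1$ at the finite places, and at most $\exp(O(1+|\kappa|^2))$ at the infinite ones. Put $s_\kappa=\tau_x^*\sigma_0\otimes\varepsilon$.

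At places of good reduction, the canonical metric is that of the model. Hence $s_\kappa$ is integral outside $\Delta$, and so is $p^{O(1)}s_\kappa$ over $\cO$. At a place dividing $\Delta\infty$, consider a fixed small polydisc around $0\in G$. There the logarithm of the norm of $\sigma_0$ is $O(1)$, and that of the tautological trivialization of $\cP_\kappa$ is $O(|\kappa|)$. It follows that $s_\kappa$ has size $O(1+|\kappa|^2)$.

{\sl The vector part.} Since $L$ is ample, $A^\natural\to A$ is isomorphic to the torsor of connections on $L$. So $L$ has a tautological connection $\nabla$ on $A^\natural$. Let $\partial_1,\dots,\partial_a$ be invariant vector fields on $A^\natural$ which lift a basis of $\Lie A$, and write $\nabla_{\partial_i}\sigma_0=y_i\sigma_0$. The functions $y_i$ are affine coordinates on the fibres over $\{\sigma_0\neq0\}$, and their derivatives along $V$ are constants. Therefore the functions $\partial_jy_i$ are constant on the fibres. For a multi-index $\lambda$, we conclude that
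\[
s'_\lambda:=\nabla_{\partial_1}^{\lambda_1}\cdots\nabla_{\partial_a}^{\lambda_a}\sigma_0=\sigma_0\cdot(y^\lambda+\text{terms of lower degree in $y$}).
\]
This is a regular section of $L$ on $A^\natural$. It is integral outside $\Delta$, and so is $p^{O(1+|\lambda|)}s'_\lambda$ over $\cO$. Its expansion is obtained from $1$ by applying $|\lambda|$ operators $\partial_i+y_i$. At the places dividing $\Delta\infty$, we apply Cauchy's inequality $|\lambda|$ times, each time shrinking a fixed polydisc by the fraction $1/(2|\lambda|)$ of its radius. We find that $s'_\lambda$ has size $O((1+|\lambda|)\log(2+|\lambda|))$.

{\sl The products.} Write each integral vector $\kappa\in[0,DS]^\rho$ as a sum of $D$ integral vectors in $[0,S]^\rho$, and let $\sigma_\kappa$ be the product of the corresponding $D$ sections of the first family. In the same way, the second family gives a section $\sigma'_\lambda$ for each integral $\lambda\in[0,DS^2]^a$. Finally, choose $\gg D^a$ linearly independent monomials $\sigma''$ of degree $D$ in a basis of $H^0(A,L)$. Let $\Sigma$ consist of all products $\sigma_\kappa\sigma'_\lambda\sigma''$. Their weights and their leading terms in $y$ show that they are linearly independent. The properties (i)--(iii) follow from those of the factors.
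\end{proof}

We consider the functions
\begin{equation} \label{equ_aux}
\Theta(z)=\sum_{\sigma\in\Sigma}\ \sum_{\mu\in\{0,\dots,r\}^m}c_{\sigma,\mu}(\theta)\,\frac{\sigma}{\sigma_0^{3D}}(\exp z)\prod_{j=1}^m\eta_j(z)^{\mu_j},
\end{equation}
where the $c_{\sigma,\mu}$ are polynomials of degree less than $r$ with integer coefficients of absolute value at most $\exp(T)$. By \eqref{equ_parameters}, the number of the pairs $(\sigma,\mu)$ is
\begin{equation} \label{equ_count}
\gg D^{d}S^{2a+\rho}r^m=(DS^2)^d\gg T^d.
\end{equation}

\subsection*{The $p$-adic estimate}

\begin{prop} \label{prop_small}
For large $\nu$, one can choose the $c_{\sigma,\mu}$, not all zero, with the following property. If $\Theta$ has order less than $T$ at $0$, then all coefficients of its lowest homogeneous term satisfy
\[
\ord_p\gg Tr\sqrt{\nu}.
\]
\end{prop}

\begin{proof}
In this proof, $G^\natural$ and $\fg$ denote the $p$-adically completed model over $\cO$ and its Lie algebra, and affine spaces are formal.

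{\sl Step 1: lifting $C$ to an affine bundle.} Let $\cC$, $U_i$, and $\iota_i$ be as in \eqref{equ_cocycle}. Modulo $\varpi$, the difference $\iota_i-\iota_j$ takes values in $V$, which is killed by $p$. Hence, for some $e\geq1$,
\[
p^e(\iota_i-\iota_j)=\exp(p^4v_{ij})
\]
with a \v{C}ech cocycle $(v_{ij})$ in $\fg\otimes\cO_\cC$. Choose cocycles $(\varphi^l_{ij})$, $1\leq l\leq c$, which give a basis of $H^1(\cC,\cO_\cC)$, and write
\[
v_{ij}=\sum_l\varphi^l_{ij}\epsilon_l+v_i-v_j\qquad\text{with $\epsilon_l\in\fg$.}
\]
Put $\psi_i=p^e\iota_i-\exp(p^4v_i)$. Let $Y\to\cC$ be the affine bundle glued from the charts $U_i\times\mathbb A^c$ by $x^l_j=x^l_i+\varphi^l_{ij}$. The maps
\[
\psi_i+\exp\Big(p^4\sum_lx_i^l\epsilon_l\Big)
\]
agree on the overlaps and define $\Psi:Y\to G^\natural$. Fix $y_0\in Y(\cO)$. After translating all $\psi_i$ by one point, we have $\Psi(y_0)=0$.

For $\eta\in\fg^*\otimes K$, the class $p^e\iota^*\eta$ is represented by the cocycle
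\[
\Big(\psi_i^*\eta,\ p^4\sum_l\eta(\epsilon_l)\varphi^l_{ij}\Big),
\qquad\text{while}\qquad
\Psi^*\eta=\psi_i^*\eta+p^4\sum_l\eta(\epsilon_l)\,dx_i^l .
\]
The class vanishes if and only if all $\eta(\epsilon_l)$ vanish and the resulting global form $(\psi_i^*\eta)$ on $\cC$ is zero. A global form on $\cC$ is zero as soon as it vanishes at one point. Therefore
\begin{equation} \label{equ_leaf}
\iota^*\eta=0\iff\Psi^*\eta=0\iff(\Psi^*\eta)(y_0)=0 .
\end{equation}
As $\iota^*$ has rank $2c$, the differential of $\Psi$ at $y_0$ is injective.

Put $h=d-2c$. Choose $w_1,\dots,w_h\in p^2\fg$ which span over $K$ a complement to the image of this differential. Write $u\cdot w=\sum u_iw_i$, and define
\[
\Phi:Y\times\mathbb A^h\to G^\natural,\qquad\Phi(y,u)=\Psi(y)+\exp(u\cdot w).
\]
On the generic fibre, $\Phi$ is a local isomorphism at $(y_0,0)$. By \eqref{equ_leaf}, we have $\eta_j(\log\Phi)=\eta_j(u\cdot w)$ near this point. Hence $(\Phi^*\sigma_0)^{3D}\,\Theta(\log\Phi)$ is the germ of the {\sl global} section
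\[
\widetilde\Theta=\sum_{\sigma,\mu}c_{\sigma,\mu}(\theta)\,\Phi^*\sigma\prod_j\eta_j(u\cdot w)^{\mu_j}
\]
of $\Phi^*L^{3D}\otimes K$. By Proposition \ref{prop_sections}(iii), there is an integer $B=O(T)$ such that $p^B\widetilde\Theta$ is integral for every choice of the $c_{\sigma,\mu}$.

{\sl Step 2: counting sections modulo $\varpi^n$.} Let $Y'\to\cC$ be the affine bundle with coordinates $\tilde x_i^l$ glued by
\begin{equation} \label{equ_glue}
\tilde x_j^l=\tilde x_i^l+\varpi\varphi^l_{ij}.
\end{equation}
We map $Y$ to $Y'$ by $\tilde x=\varpi x$. Since $p^4/\varpi\in p^2\cO$, both $\Phi$ and $p^B\widetilde\Theta$ come from $Y'\times\mathbb A^h$.

The ideal $I=(\varpi,\tilde x^1,\dots,\tilde x^c)$ is well defined on $Y'$. It cuts out a copy of $C$, and $I\cO_Y=\varpi\cO_Y$. The $\cO_C$-module $I^j/I^{j+1}$ has a local basis consisting of the monomials of degree $j$ in these $c+1$ generators. By \eqref{equ_glue}, the transition matrices are unipotent and triangular when the monomials are ordered by their degree in $\tilde x$. Consequently, the sheaf
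\[
\mathcal M_n=\Phi^*L^{3D}\big/(I^n,u_1^T,\dots,u_h^T)\,\Phi^*L^{3D}
\]
on $Y'\times\mathbb A^h$ has a filtration with at most $n^{c+1}T^h$ graded pieces. Each of them is the $3D$-th power of one fixed line bundle on $C$. Since $C$ is projective of dimension $c$ over a finite field,
\begin{equation} \label{equ_few}
\log\#H^0(\mathcal M_n)\ll D^cn^{c+1}T^{d-2c}.
\end{equation}

{\sl Step 3: the box principle.} By \eqref{equ_count}, the logarithm of the number of families $(c_{\sigma,\mu})$ with coefficients in $[0,\exp(T)]$ is $\gg rT^{d+1}$. This exceeds \eqref{equ_few} for some integer $n$ with
\begin{equation} \label{equ_n}
n\gg T\,(rS^{2c})^{1/(c+1)}\geq Tr\,\nu^{c/(c+1)}\geq Tr\sqrt\nu .
\end{equation}
Subtracting two families with the same image, we find a non-zero family for which $p^B\widetilde\Theta$ maps to zero in $H^0(\mathcal M_n)$.

On $Y\times\mathbb A^h$, this section vanishes modulo $(\varpi^n,u_1^T,\dots,u_h^T)$. So its Taylor coefficients of degree less than $T$ at $(y_0,0)$, taken in integral coordinates and an integral trivialization, are divisible by $\varpi^n$. The lowest homogeneous terms of $\widetilde\Theta$ and $\Theta$ differ by a fixed invertible linear substitution and by the $3D$-th power of a fixed constant. Passing from $p^B\widetilde\Theta$ to $\Theta$ therefore lowers the valuations by $O(T)$, which is negligible in comparison with \eqref{equ_n}.
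\end{proof}

\begin{rem}
Using the box principle to make an auxiliary function small, rather than to make it vanish, is an idea of Waldschmidt \cite{Waldschmidt}. The count \eqref{equ_few} is modelled on Hartshorne's count of sections on formal neighborhoods \cite{Hartshorne}.
\end{rem}

\subsection*{The zero estimate}

\begin{prop} \label{prop_zero}
There is a choice of $C_0$, independent of $\nu$, such that $\Theta$ has order less than $T$ at $0$ whenever the $c_{\sigma,\mu}$ are not all zero.
\end{prop}

\begin{proof}
We work over $\Qb_p$, and the implied constants in this proof do not depend on $C_0$. Put
\[
\bG=G^\natural\times\Ga^m,\qquad W=\{(z,\eta_1(z),\dots,\eta_m(z))\}\subset\Lie\bG .
\]
We compactify every factor of the linear part $\Gm^\rho\times V\times\Ga^m$ to a projective line. This gives an equivariant compactification $X\to A$ of $\bG$. Let $B_1,B_2,B_3$ be the sums of the boundary divisors which belong to the three factors, and let
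\[
\cL=L^{3D}\otimes\cO_X(DS\,B_1+aDS^2B_2+rB_3).
\]
By Proposition \ref{prop_sections}(i), $\Theta$ is the expansion along $W$ of a non-zero section $s\in H^0(X,\cL)$. Every boundary divisor has a numerically trivial normal bundle. So it is nef, and its square is numerically zero. Thus $\cL$ is nef, and
\[
(\cL^{d+m})\ll D^a(DS)^\rho(DS^2)^ar^m .
\]

Suppose that $\Theta$ has order at least $T$.

{\sl Step 1: an obstructing subgroup.} We claim that there is a connected algebraic subgroup $H\neq\bG$, with closure $X_H$ in $X$, such that
\begin{equation} \label{equ_philippon}
\binom{T_0+w}{w}\,(\cL^{\dim H}\cdot X_H)\leq2^{d+m}(\cL^{d+m}),
\end{equation}
where $w=\dim W/(W\cap\Lie H)$. This is Philippon's zero estimate \cite{Philippon}, in the language of \cite{Nakamaye}. Since $\cL$ varies with $\nu$, we recall the argument.

Let $Z_j\subset\bG$ be the set where $s$ and its derivatives along $W$ of order at most $jT_0$ vanish. Then $0\in Z_{d+m}\subset\dots\subset Z_0\neq\bG$. So, for some $j$, the sets $Z_j$ and $Z_{j+1}$ have a common irreducible component $Z$ of dimension $\dim Z_j$. Let $J$ be the ideal sheaf on $\bG$ generated by the derivatives along $W$, of order at most $jT_0$, of all $\tau_x^*s$ with $x\in Z$. Its zero set $\{y\ |\ y+Z\subset Z_j\}$ is a finite union of cosets of the stabilizer of $Z$. Let $H$ be the identity component of this stabilizer.

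Since $H+Z\subset Z_{j+1}$, the derivatives along $W$ of order at most $T_0$ of the elements of $J$ vanish on $H$. By \cite[Proposition 4.7]{Philippon}, the length of $\cO_\bG/J$ at the generic point of $H$ is at least $\binom{T_0+w}{w}$.

The boundary divisors are translation invariant. By the theorem of the square, for $s'\in H^0(A,L^{3D})$, the product $\tau_x^*s\otimes\tau_{-x}^*s'$ is therefore a section of $\cL\otimes L^{3D}$ which, locally in $x$, depends regularly on $x$. We differentiate it in $x$ along $W$ and use the Leibniz rule to see that $J$ is generated by global sections of $\cL\otimes L^{3D}$. Now intersect $\operatorname{codim}H$ general members of this linear system, discarding at each step the components which do not contain $H$. Since $\cL$, $L$, and $\cL\otimes L^{-3D}$ are nef, we obtain \eqref{equ_philippon}.

{\sl Step 2: the degree of the subgroup.} Let $H_1$ and $G_1$ be the images of $H$ in $G^\natural$ and in $G$, and let $U=H\cap\Ga^m$. Like every connected subgroup of a semiabelian variety over $\Qb$, the group $G_1$ is defined over $\Qb$. Let $a'$ and $\rho'$ be the dimensions of the abelian and the toric parts of $G'=G/G_1$. Put
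\[
v'=a-\dim(H_1\cap V),\qquad m'=m-\dim U .
\]
The expansion of $(\cL^{\dim H}\cdot X_H)$ consists of non-negative terms. On the linear part of $H$, we can choose $\rho-\rho'$ coordinates of $\Gm^\rho$, $a-v'$ coordinates of $V$, and $m-m'$ coordinates of $\Ga^m$ which together form a transcendence basis. The corresponding term gives
\[
(\cL^{\dim H}\cdot X_H)\geq D^{a-a'}(DS)^{\rho-\rho'}(DS^2)^{a-v'}r^{m-m'}.
\]
Let $w_1=a'+\rho'+v'$ be the codimension of $H_1$ in $G^\natural$. Since $W$ projects isomorphically onto $\fg$, we have $w\geq w_1$. Now \eqref{equ_philippon} becomes
\begin{equation} \label{equ_obstruction}
C_0^w\,(DS^2)^{w-w_1}S^{d(G')}\ll r^{m'}.
\end{equation}
If $w>w_1$, this is impossible for large $C_0$, because $D=r^m$.

{\sl Step 3: the case $w=w_1$.} In this case, $W\cap\Lie H$ projects onto $\Lie H_1$. So $H/U$ is the graph of a homomorphism $H_1\to\Ga^m/U$ whose differential is induced by $(\eta_1,\dots,\eta_m)$.

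The group $G_1^\natural$ has no non-zero homomorphism to $\Ga$. The quotient by $H_1$ of the preimage of $G_1$ in $G^\natural$ is a vector group. Hence the natural map $G_1^\natural\to G^\natural$ lands in $H_1$, and its composition with $H_1\to\Ga^m/U$ is zero. We obtain $m'$ independent linear combinations of the $\eta_j$ which vanish in $\HdR(G_1)\otimes\Qb_p$. They belong to $\HdR(G')\otimes\Qb_p$, by the exact sequence
\[
0\to\HdR(G')\to\HdR(G)\to\HdR(G_1)\to0 .
\]
Both $\HdR(G')$ and the span of the $\eta_j$ are defined over $F$, and so is their intersection. Thus $m'\leq m(G')$, and \eqref{equ_semistable} gives
\[
r^{m'}\leq\nu^{d\cdot m(G')}\leq\nu^{m\cdot d(G')}=S^{d(G')}.
\]
For large $C_0$, the inequality \eqref{equ_obstruction} now forces $w=0$. But then $w_1=0$, so that $H_1=G^\natural$, $G'=0$, and $m'=0$. This means that $H=\bG$, a contradiction.
\end{proof}

\subsection*{Conclusion of the proof}
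We fix $C_0$ as in Proposition \ref{prop_zero} and take $\Theta$ as in Proposition \ref{prop_small}. Consider a non-zero derivative of $\Theta$ at $0$ of the lowest possible order. This order is less than $T$. We multiply the derivative by $\Delta^{O(T\log\nu)}$ in order to clear the denominators, and call the result $\Xi_\nu$. Then
\[
\Xi_\nu\neq0,\qquad\ord_p\Xi_\nu\gg Tr\sqrt\nu .
\]

By Proposition \ref{prop_sections}(ii) and Cauchy's inequality, $\Xi_\nu$ is the value of a polynomial over $\Z$ at $\theta$, at the coefficients of the $\eta_j$, and at a basis of $\cO_k$. This polynomial has degree $O(r)$ and coefficients of absolute value at most $\exp(O(T\log\nu))$. Its arguments are fixed elements which are integral over $\Z[\theta]$, and they generate a fixed finite extension of $\Q(\theta)$. The norm of $\Xi_\nu$ from this extension is therefore $Q_\nu(\theta)$, where $0\neq Q_\nu\in\Z[X]$. Estimating each conjugate, we find that
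\[
|Q_\nu(x)|\leq\exp(O(T\log\nu))\,(1+|x|)^{O(r)}\qquad\text{for all $x\in\C$.}
\]
Moreover, all conjugates of $\Xi_\nu$ over $\Q(\theta)$ are $p$-adic integers, so that $|Q_\nu(\theta)|_p\leq|\Xi_\nu|_p$. Let $M$ denote the Mahler measure. For suitable constant multiples $\delta_\nu$ of $r$ and $h_\nu$ of $T\log\nu$, we have shown that
\begin{equation} \label{equ_gelfond}
\deg Q_\nu\leq\delta_\nu,\qquad\log M(Q_\nu)\leq h_\nu,\qquad
\frac{-\log|Q_\nu(\theta)|_p}{\delta_\nu h_\nu}\gg\frac{\sqrt\nu}{\log\nu}.
\end{equation}

This contradicts the $p$-adic form of Gelfond's criterion (cf. \cite{Adams}), whose short proof we include. Note that $\delta_\nu\leq h_\nu$, and that $\delta_{\nu+1}/\delta_\nu$ and $h_{\nu+1}/h_\nu$ tend to $1$. The function
\[
t_\nu(P)=\delta_\nu\log M(P)+h_\nu\deg P
\]
is additive on products, and $t_\nu(Q_\nu)\leq2\delta_\nu h_\nu$. By \eqref{equ_gelfond}, $Q_\nu$ has an irreducible factor $P_\nu\in\Z[X]$ with
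\[
-\log|P_\nu(\theta)|_p\,/\,t_\nu(P_\nu)\longrightarrow\infty .
\]
For large $\nu$, this factor is not a constant. The resultant $R_\nu\in\Z$ of $P_\nu$ and $P_{\nu+1}$ lies in the ideal which they generate in $\Z[X]$, so
\[
|R_\nu|_p\leq\max\big(|P_\nu(\theta)|_p,|P_{\nu+1}(\theta)|_p\big).
\]
On the other hand,
\begin{align*}
|R_\nu|&\leq2^{\deg P_\nu\deg P_{\nu+1}}M(P_\nu)^{\deg P_{\nu+1}}M(P_{\nu+1})^{\deg P_\nu}\\
&\leq\exp\big(O(\min(t_\nu(P_\nu),t_{\nu+1}(P_{\nu+1})))\big).
\end{align*}
For large $\nu$, we obtain $|R_\nu|\cdot|R_\nu|_p<1$. Hence $R_\nu=0$ and $P_{\nu+1}=\pm P_\nu$. So, up to sign, $P_\nu$ is eventually one fixed polynomial $P$, and $|P(\theta)|_p\leq\exp(-h_\nu)$ for all large $\nu$. Therefore $P(\theta)=0$, although $\theta$ is transcendental. Theorem \ref{thm_main} is proved. \qed

\end{document}
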